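\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem, geometry, hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\pair}[2]{\langle #1, #2 \rangle}
\newcommand{\up}[1]{\lceil #1 \rceil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

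\numberwithin{equation}{section}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Newton strata for spherical varieties]{On nonemptiness of Newton strata for spherical varieties over the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group over a $p$-adic field and $Z$ a split spherical $G$-variety with connected Borel stabilizers. We determine which $G$-bundles on the Fargues--Fontaine curve carry a section of the associated $Z$-fibration with a prescribed singularity. The answer is an inequality of Mazur type for a rounding of the Newton point along some parabolic orbit in $Z$. For homogeneous $Z$, the open orbit alone detects the unobstructed sections. We also show that exactly the same Harder--Narasimhan types occur on smooth projective curves of any positive genus in characteristic $0$. The proof deforms a section until its generic stabilizer preserves the canonical reduction.
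\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main result}\label{intro}$ $

Let $G$ be a reductive group over a finite extension $E$ of $\Q_p$, and let $X$ be the Fargues--Fontaine curve, with its distinguished point $\infty$. The $G$-bundles $\cE_b$ on $X$ are indexed by the Kottwitz set $B(G)$ \cite{Far}. A Newton stratum $\Gr_{G,\mu,b}^{b'}$ of the $\BdR^+$-Grassmannian is nonempty precisely when $\cE_b$ and $\cE_{b'}$ differ by a modification of type $\mu$ at $\infty$. For basic $b$, this is decided by a single inequality, due to Rapoport \cite{Rap}, Chen--Fargues--Shen \cite{CFS} and Viehmann \cite{Vie}. For arbitrary $b$, Hong \cite{Hong} found an inductive criterion when $G = \GL_n$ and $\mu$ is minuscule. It rests on the classification of extensions of vector bundles developed in \cite{BFH, HongExt, CT}. More recently, Wu \cite{Wu} described the strata that are nonempty and Hodge--Newton decomposable.

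Modifications and extensions are two instances of one question. A $G$-variety $Z$ and a $G$-bundle $\cE$ give a fibration $\cE(Z) = \cE \times^G Z$ over $X$. Let $\Omega \subseteq Z(\BdR)$ be a subset stable under $G(\BdR^+)$. By a \emph{section of type $\Omega$} we mean a section of $\cE(Z)$ over $X - \infty$ whose expansion at $\infty$ lies in $\Omega$. The bundles equipped with such a section fall into \emph{Newton strata} according to the class of the bundle, and we ask for the set
\[ B(Z,\Omega) := \{ b \in B(G) : \cE_b \text{ has a section of type } \Omega \} \]
of nonempty strata. Modifications correspond to $G \times G$ acting on $G$. Other choices of $Z$ describe exact sequences of any length, alternating forms, or generic reductions to a subgroup. For $\Omega = Z(\BdR^+)$ we are asking for the image of the map $\Bun_G^Z \to \Bun_G$ that defines the period sheaf in the relative Langlands program of Ben-Zvi--Sakellaridis--Venkatesh \cite{BZSV}, which Takaya--Lin \cite{TL} have brought to the Fargues--Fontaine curve.

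In this paper we answer the question for spherical varieties. Suppose that $G$ is split with simply connected derived group, and fix a Borel subgroup $B$. We call $Z$ \emph{split spherical} if it is the union of finitely many $B$-orbits of $E$-rational points. We say that $Z$ has \emph{connected stabilizers} if the stabilizers of these points in $B$ are connected.

Some notation is needed for the statement. For a $B$-orbit $O \subseteq Z$, let $\Lambda_O$ be the lattice of weights $\chi$ of the $B$-eigenfunctions $f_\chi$ on $O$. A point $z \in O(\BdR)$ has a \emph{pole vector} $\theta(z) \in \Hom(\Lambda_O, \Z)$, given by $\pair{\chi}{\theta(z)} = -\ord f_\chi(z)$. Let $\Gamma_O$ be the monoid generated by the vectors $-\theta(z)$ with $z \in O(\BdR) \cap Z(\BdR^+)$. It has finitely many generators, which can be read off from a resolution of the closure of $O$.

For $b \in B(G)$, let $\nu_b$ be the dominant Harder--Narasimhan (HN) vector of $\cE_b$ and $P_b \supseteq B$ the associated parabolic subgroup. Each $P_b$-orbit $Y \subseteq Z$ has an open $B$-orbit $O$, whose complement is a union of prime divisors $D$ called \emph{colors}. A color has a vector $\rho_D \colon \chi \mapsto \ord_D f_\chi$ and a weight $\chi_D$, namely the weight of the canonical section of $\cO_Y(D)$ for a $P_b$-linearization. We round up the HN vector along $Y$ by setting
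\begin{equation}\label{rounding}
\up{\nu_b}_Y := \nu_b|_{\Lambda_O} + \sum_D \big( \up{\pair{\chi_D}{\nu_b}} - \pair{\chi_D}{\nu_b} \big) \rho_D.
\end{equation}

\begin{theorem}\label{main intro}
Let $Z$ be split spherical with connected stabilizers. An element $b \in B(G)$ lies in $B(Z,\Omega)$ if and only if there exist a $P_b$-orbit $Y \subseteq Z$, with open $B$-orbit $O$, and a point $z \in \Omega \cap O(\BdR)$ such that
\[ \theta(z) - \up{\nu_b}_Y \in \Gamma_O. \]
In particular, $\cE_b(Z)$ has a global section if and only if $-\up{\nu_b}_Y \in \Gamma_O$ for some $Y$.
\end{theorem}

To see the rounding at work, let $G = \GL_2$ act on ordered pairs of distinct lines, and let $\Omega$ consist of the pairs with contact order $m$. For basic $b$ the only orbit is $Y = Z$. Here $\Lambda_O$ is generated by the simple root, there are two colors, each with $\rho_D = 1$, and the largest pole vector on $\Omega$ is $m$. Although $\nu_b$ restricts to $0$ on $\Lambda_O$, we have $\up{\nu_b}_Y = \frac12 + \frac12$ in odd degree. Thus a stable bundle of rank $2$ occurs exactly when $m \geq 1$.

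Our second result identifies the contribution of the open orbit. For homogeneous $Z$, call a section \emph{unobstructed} if it follows every first order deformation of the bundle without changing its type; see Definition \ref{unobstructed}. We state here the case $\Pic(Z) = 0$, where no rounding is needed. The general case is Theorem \ref{mazur}.

\begin{theorem}\label{mazur intro}
Let $Z$ be split spherical and homogeneous with $\Pic(Z) = 0$, and assume that its open $B$-orbit has connected stabilizers. Let $z \in Z(\BdR)$. Then $\cE_b$ has an unobstructed section of type $G(\BdR^+)z$ if and only if
\[ \pair{\chi}{\nu_b} \leq \max_{f \in V} \big( {-\ord f(z)} \big) \]
for every irreducible submodule $V \subseteq E[Z]$, where $\chi$ is the highest weight of $V$.
\end{theorem}

For modifications of type $\mu$ between two arbitrary bundles, this condition reads
\[ \nu_b + \nu_{b'}^* \leq \mu, \]
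where $\nu^* = -w_0\nu$. For basic $b$ it is the inequality of \cite{Rap, CFS, Vie}. So that inequality survives in a symmetric form for all $b$, as the exact criterion for an unobstructed modification.

Finally, the answer in Theorem \ref{main intro} is not special to the Fargues--Fontaine curve. Let $X'$ be a smooth projective connected curve over the residue field $C$ of $\BdR^+$. Choose a point $\infty \in X'$ and identify its completed local ring with $\BdR^+ \simeq C[[t]]$ as an $E$-algebra, so that sections of type $\Omega$ make sense on $X'$.

\begin{theorem}\label{transfer intro}
Let $Z$ be as in Theorem \ref{main intro}, and assume that $X'$ has genus at least $1$. Then $b$ lies in $B(Z,\Omega)$ if and only if some $G$-bundle on $X'$ with HN vector $\nu_b$ has a section of type $\Omega$.
\end{theorem}

In particular, the classifications in \cite{BFH, HongExt, CT, Hong} also describe HN polygons on curves of every positive genus. For extensions of stable bundles, the corresponding classical result is Lange's conjecture, proved by Russo--Teixidor i Bigas \cite{RT}.

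We note the limits of these results. Connectedness of the generic stabilizer is a standard hypothesis in \cite{BZSV}. We use connectedness only to construct sections, but we prove no existence statement for varieties such as $\GL_n/\mathrm{O}_n$, or for nonsplit groups. We also work with $C$-points throughout, and do not study dimensions.

\subsection{Outline of the proof}$ $

After passing to the canonical reduction of $\cE_b$, a section lies generically in one $P_b$-orbit $Y$. Each color $D$ of $Y$ then produces a line bundle quotient of a semistable bundle of slope $\pair{\chi_D}{\nu_b}$. The degree of this quotient is at least $\up{\pair{\chi_D}{\nu_b}}$. A degree formula relates these degrees to the singularities of the section, and the necessity of our criterion follows. This use of colors is modeled on the Zastava spaces of Gaitsgory--Nadler \cite{GN} and Sakellaridis--Wang \cite{SW}. The rounding is similar to the integral approximation of Newton points in Hamacher--Viehmann \cite{HV}.

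Conversely, gluing gives a $P_b$-bundle and a section with the required singularities and degrees. The difficulty is to make the Levi bundle semistable. We show that a least unstable pair has its canonical reduction fixed by the generic stabilizer of the section. The reduction then comes from an equivariant map of $Y$ to a flag variety. Its degree can thus be expressed through the colors, and has the wrong sign unless the reduction is trivial.

On an algebraic curve, the first half of this argument is a variant of the computation of tangent spaces to HN strata by Atiyah--Bott \cite{AB}. On $X$ we reglue the pair along a one-parameter subgroup with parameter in $E$, and use a perturbation lemma for operators between $p$-adic Banach spaces.

\subsection{Notations and conventions}$ $

The following data are fixed:
\begin{itemize}
\item $E$ is a finite extension of $\Q_p$, and $C$ is a complete algebraically closed extension of $E$.
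\item $X$ is the Fargues--Fontaine curve of $(E, C^\flat)$, with function field $F$. A closed point $x$ has completed local ring $R_x$ with fraction field $K_x$, and $R_\infty = \BdR^+$.
\item $G$ is a split reductive group over $E$ with simply connected derived group, $B$ is a Borel subgroup, and $T \subseteq B$ is a split maximal torus.
\end{itemize}
Any split reductive group is the quotient of such a $G$ by a central split torus, and its bundles lift to $G$. The condition on the derived group is therefore harmless.

Varieties are reduced, separated and of finite type. Groups act on functions by $(gf)(z) = f(g^{-1}z)$. We write $\N = \Z_{\geq 0}$. For a simple root $\alpha$, we denote by $P_\alpha$ the minimal parabolic subgroup and by $\omega_\alpha \in X^*(T)$ a fundamental weight. The letter $P$ stands for a parabolic subgroup containing $B$, with Levi quotient $M$.

\section{Preliminaries}

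This section collects what we need about bundles on $X$ and about loops in spherical varieties.

\subsection{Bundles on the Fargues--Fontaine curve}$ $

\begin{prop}\label{curve facts}
The following statements hold.
\begin{enumerate}[label=(\arabic*)]
\item \cite[Th\'eor\`eme 6.5.2]{FF} The scheme $X$ is Dedekind and has infinitely many closed points, all with algebraically closed residue field. The degree of a line bundle is the sum of the orders of any nonzero rational section.
\item \cite[\S 8.2]{FF} Every vector bundle is a sum of stable bundles $\cO(a)$ with $a \in \Q$, and tensor products of semistable bundles are semistable. The space $H^0(\cO(a))$ is zero for $a<0$, is $E$ for $a=0$, and has infinite dimension for $a>0$. The space $H^1(\cO(a))$ vanishes if and only if $a \geq 0$. Coherent sheaves have no $H^2$.
\item\label{gaga} \cite{Ked}, \cite[\S 8.7]{KL}, \cite[\S II.2]{FS} The adic curve has the same vector bundles and cohomology as $X$. Its classical points correspond to the closed points of $X$, with the same completed local rings. It is a union of two annuli $U_1$ and $U_2$ such that $U_1$, $U_2$ and $U_{12} = U_1 \cap U_2$ are the adic spectra of noetherian Banach $E$-algebras.
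\item\label{generation} \cite[Theorem 1.2.1]{HongSub} A vector bundle of rank $n$ with nonnegative slopes contains $\cO^n$ as a subsheaf.
\end{enumerate}
\end{prop}

\begin{defn}
The \emph{slope} of a $P$-bundle $\cE$ is the element $\nu \in X_*(T)_\Q$, central in $M$, with $\pair{\eta}{\nu} = \deg \cE(\eta)$ for all $\eta \in X^*(P)$. We write $\cE_M$ for the induced $M$-bundle.
\end{defn}

\begin{prop}[{\cite{Far}, \cite[Theorem 1.7]{CFS}}]\label{canonical}
Every $M$-bundle $\cE$ has a unique \emph{canonical reduction} to a standard parabolic subgroup. It is characterized by two conditions: the Levi bundle is semistable, and the slope $\nu$ is positive on the roots of the unipotent radical. For a representation $V$ of $M$, the HN filtration of $\cE(V)$ is induced by the filtration of $V$ by the weights of the \emph{HN vector} $\nu$, and these weights are its slopes. Moreover, a $G$-bundle is determined by its HN vector.
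\end{prop}

The last assertion uses that $G$ is split and $\pi_1(G)$ is torsion free.

\begin{lemma}\label{faithful}
Let $u \colon \cF \to \cN$ be a nonzero map of vector bundles, where $\cN$ has negative slopes. Then $H^1(u) \neq 0$.
\end{lemma}

\begin{proof}
Put $n = \rk \cN$. The slopes of $\cN$ are at most $-1/n$, so $\cN^\vee \otimes \cO(-1/n)$ is generically generated by its sections, by Proposition \ref{curve facts}\ref{generation}. After composing $u$ with a suitable one, we may assume $\cN = \cO(-1/n)$. A nonzero locally free quotient of $\operatorname{coker}(u)$ has rank less than $n$ and slope greater than $-1/n$, hence nonnegative degree. Thus $H^1(\operatorname{coker}(u)) = 0$, and $H^1(u)$ surjects onto the nonzero space $H^1(\cN)$.
\end{proof}

\begin{lemma}\label{perturbation}
Let $\cV$ be a vector bundle with nonpositive slopes and $\xi$ an endomorphism of $\cV|_{U_{12}}$. For small $c \in E$, let $\cV_c$ be obtained by gluing $\cV|_{U_1}$ and $\cV|_{U_2}$ along $\exp(c\xi)$.
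\begin{enumerate}[label=(\arabic*)]
\item We have $\dim_E H^0(\cV_c) \leq \dim_E H^0(\cV)$ for all small $c$.
\item If equality holds for all small $c$, the cocycle $\xi v$ has trivial class in $H^1(\cV)$ for every $v \in H^0(\cV)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cohomology of $\cV_c$ is computed by the map of Banach spaces
\[ A_c \colon \cV(U_1) \oplus \cV(U_2) \longrightarrow \cV(U_{12}), \qquad (v_1, v_2) \longmapsto v_1 - \exp(c\xi) v_2. \]
We first check that $A_0$ has closed image. Proposition \ref{curve facts}\ref{generation}, applied to $\cV^\vee$, gives an injection $\cV \to \cO^n$. Since the three algebras are noetherian, it induces closed embeddings on sections. The \v{C}ech differential of $\cO^n$ is surjective with finite dimensional kernel, so it takes closed subspaces to closed subspaces. This proves the claim.

Choose a closed complement $N'$ of the finite dimensional space $N = \ker A_0$. By the open mapping theorem, $A_0$ is bounded below on $N'$. The same then holds for $A_c$, uniformly for small $c$. Hence the projection $\ker A_c \to N$ is injective, which gives (1).

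In the situation of (2), this projection is bijective. Given $v \in N$, choose $w_c \in N'$ with $A_c(v + w_c) = 0$. Since $A_c v = O(c)$, we have $w_c = O(c)$, and therefore $A_0 w_c = c\,\xi v + O(c^2)$. Thus $\xi v$ is the limit of $A_0(w_c/c)$, and lies in the image of $A_0$.
\end{proof}

\subsection{Colors and loops in spherical varieties}\label{colors}$ $

From now on $Z$ is a split spherical variety. Let $Y \subseteq Z$ be a $P$-orbit and $O \subseteq Y$ its open $B$-orbit. Fix $y \in O(E)$ and let $H$ be its stabilizer in $P$. The quotient $(B \cap H) \backslash H$ is open in $B \backslash P$, so $H$ is connected whenever $B \cap H$ is.

We use the following standard facts \cite{KKV}. The orbit $O$ is affine with trivial Picard group, and its invertible functions are the $B$-eigenfunctions $f_\chi$. Every line bundle on $Y$ has a $P$-linearization, because $\Pic(P) = 0$. Two linearizations differ by a character of $P$, and a nowhere vanishing section of a linearized line bundle is a $P$-eigenvector.

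The complement $Y - O$ is a union of prime divisors, the colors. They are closures of $B$-orbits and hence geometrically irreducible. For each color $D$, fix a linearization of $L_D = \cO_Y(D)$. The canonical section $1_D$ is a $B$-eigenvector, say of weight $\chi_D$. It generates an irreducible $M$-module $V_D \subseteq H^0(Y, L_D)$, which has no base points. If $\nu \in X_*(T)_\Q$ is integral on $X^*(P)$, formula \eqref{rounding} defines a vector $\up{\nu}_Y$ that does not depend on the linearizations.

\begin{defn}
Put $\Xi = X^*(P) \oplus \bigoplus_D \Z$. For $\gamma = (\eta, (r_D)) \in \Xi$, let $L_\gamma = \eta \otimes \bigotimes_D L_D^{\otimes r_D}$. Its rational section $1_\gamma = \prod 1_D^{r_D}$ has weight $\chi_\gamma = \eta + \sum r_D \chi_D$. We call $\gamma$ \emph{effective} if all $r_D$ are nonnegative. In that case $V_\gamma \subseteq H^0(Y, L_\gamma)$ denotes the irreducible $M$-module generated by $1_\gamma$.
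\end{defn}

\begin{lemma}\label{picard}
For every algebraically closed field $k \supseteq E$, there is an exact sequence
\[ 0 \longrightarrow \Lambda_O \longrightarrow \Xi \longrightarrow \Pic^P(Y_k) = X^*(H_k) \longrightarrow 0. \]
The second map is $\gamma \mapsto L_\gamma$. The first sends $\chi$ to the element $\gamma(\chi)$ with $r_D = \pair{\chi}{\rho_D}$ and $\chi_{\gamma(\chi)} = \chi$. Moreover, $u_\chi := f_\chi^{-1} 1_{\gamma(\chi)}$ is a $P$-invariant trivialization of $L_{\gamma(\chi)}$.
\end{lemma}

\begin{proof}
The colors generate $\Pic(Y_k)$, so the second map is surjective. For $r_D = \pair{\chi}{\rho_D}$, the section $f_\chi^{-1} \prod 1_D^{r_D}$ has no zeros or poles. Its weight is thus a character of $P$, and twisting by the opposite character makes it invariant. Conversely, an invariant trivialization of $L_\gamma$ has the form $f^{-1} 1_\gamma$, where $f$ is an eigenfunction of weight $\chi_\gamma$ with divisor $\sum r_D D$.
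\end{proof}

Let $R$ be a complete discrete valuation ring containing $E$, with algebraically closed residue field and with fraction field $K$. We define $\theta(z)$ for $z \in O(K)$ as in \S\ref{intro}.

\begin{defn}
For $z \in Y(K)$, let $\cL_{D,z}$ be the image of $V_D \otimes R$ in the $K$-line $z^*L_D$. Taking tensor products gives a lattice $\cL_{\gamma,z} \subseteq z^*L_\gamma$ for each $\gamma \in \Xi$. We define $\lambda(z) \in \Hom(\Lambda_O, \Z)$ by letting $\pair{\chi}{\lambda(z)}$ be the order of $u_\chi$ with respect to $\cL_{\gamma(\chi),z}$.
\end{defn}

\begin{remark}
For $P = G$, this is up to sign the invariant valuation attached to $z$ by Luna--Vust \cite{LV}.
\end{remark}

\begin{lemma}\label{loops}
Let $z \in Y(K)$.
\begin{enumerate}[label=(\arabic*)]
\item The vector $\lambda(z)$ depends only on the orbit $P(R)z$, and vanishes if $z \in Y(R)$.
\item\label{theta lambda} If $z \in O(K)$, then $\lambda(z) = \theta(z) + \sum_D n_D(z) \rho_D$, where $n_D(z) \in \N$ is the order of $1_D$ with respect to $\cL_{D,z}$.
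\item\label{generic translate} Some $z' \in P(R)z$ lies in $O(K)$ and satisfies $\theta(z') = \lambda(z)$.
\item\label{cartan} If $\gamma$ is effective, the image of $V_\gamma \otimes R$ in $z^*L_\gamma$ is $\cL_{\gamma,z}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) holds because $u_\chi$ is an invariant trivialization and each $V_D$ is $P$-stable without base points. Statement (2) follows from the formula for $u_\chi$.

The translates of $1_D$ span $V_D$. Hence the condition that $g1_D$ generate $\cL_{D,z}$ defines a nonempty open subset of $P$ over the residue field. Since $P$ is irreducible and $P(E)$ is Zariski dense, one $g \in P(E)$ works for all $D$. The point $z' = g^{-1}z$ gives (3). Finally, for effective $\gamma$ every translate of $1_\gamma$ lies in $\cL_{\gamma,z}$, and $g1_\gamma$ generates it. This gives (4).
\end{proof}

\begin{lemma}\label{monoid}
Let $\widetilde{O}$ be a resolution of singularities of the closure of $O$ in $Z$ which is an isomorphism over $O$. For each prime divisor $D$ of $\widetilde{O}_{\overline{E}}$ outside $O$, let $\rho_D$ be the vector $\chi \mapsto \ord_D f_\chi$. Then each $\rho_D$ is of the form $-\theta(z)$ with $z \in O(K) \cap Z(R)$, and each such $-\theta(z)$ lies in $\sum_D \N \rho_D$. In particular, $\Gamma_O = \sum_D \N \rho_D$ may be computed with any $R$. It contains $\rho_D$ for every color $D$ of $Y$.
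\end{lemma}

\begin{proof}
Fix an embedding of $\overline{E}$ in $R$. A point $z \in O(K) \cap Z(R)$ lifts to $\widetilde{O}(R)$ by properness. Since $\widetilde{O}$ is smooth, we get $-\theta(z) = \sum m_D \rho_D$, where $m_D$ is the order of contact with $D$. An arc transversal to $D$ at a general point gives $-\theta(z) = \rho_D$. The same construction in $Y$ applies to a color.
\end{proof}

\section{Nonempty Newton strata for spherical varieties}

The deformation argument is in \S\ref{deform}, and Theorem \ref{main intro} is deduced from it in \S\ref{classify}. We treat unobstructed sections in \S\ref{free}, compute the local data for two families of examples in \S\ref{explicit}, and turn to algebraic curves in \S\ref{genus}. The notation of \S\ref{colors} remains in force.

\subsection{Deformations of sections}\label{deform}$ $

\begin{defn}
A \emph{$Y$-pair} $(\cE, s)$ consists of a $P$-bundle $\cE$ on $X$ and a rational section $s$ of $\cE(Y)$. We attach to it the following data.
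\begin{enumerate}[label=(\arabic*)]
\item The \emph{generic stabilizer} $H_s$ is the group of automorphisms of $\cE_F$ fixing $s$. It is a form of $H$ over $F$.
\item For a closed point $x$, the \emph{expansion} $s_x \in Y(K_x)$ is defined up to $P(R_x)$ by trivializing $\cE$ over $R_x$.
\item The line bundle $\cL_D$ is the image of $\cE(V_D)$ in the $F$-line $s^*L_D$. For $\gamma = (\eta, (r_D))$, we put $\cL_\gamma = \cE(\eta) \otimes \bigotimes \cL_D^{\otimes r_D}$.
\item The \emph{degree} $d_s \colon \Xi \to \Z$ is the homomorphism $\gamma \mapsto \deg \cL_\gamma$.
\end{enumerate}
Two pairs are \emph{similar} if they have the same degree and the same orbit $P(R_x)s_x$ at every $x$.
\end{defn}

\begin{lemma}\label{degree formula}
Let $(\cE, s)$ be a $Y$-pair, and let $\nu \in X_*(T)_\Q$ satisfy $\pair{\eta}{\nu} = \deg \cE(\eta)$ for all $\eta \in X^*(P)$. Put $n_D = \deg \cL_D - \pair{\chi_D}{\nu}$. Then
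\[ d_s|_{\Lambda_O} = \sum_x \lambda(s_x) = \nu|_{\Lambda_O} + \sum_D n_D \rho_D. \]
\end{lemma}

\begin{proof}
The invariant section $u_\chi$ gives a rational section of $\cL_{\gamma(\chi)}$ of order $\pair{\chi}{\lambda(s_x)}$ at $x$. This proves the first equality. The second follows from the identity $d_s(\gamma) = \pair{\chi_\gamma}{\nu} + \sum r_D n_D$.
\end{proof}

We view the canonical reduction of $\cE_M$ as a section $\sigma$ of $\cE(P/Q)$, where $B \subseteq Q \subseteq P$. The bundle $\sigma^* T_{P/Q}$ has negative slopes.

\begin{prop}\label{key}
Assume that $H$ is connected. Every $Y$-pair is similar to a pair $(\cE, s)$ for which $H_s$ fixes the canonical reduction of $\cE_M$ at the generic point.
\end{prop}

\begin{proof}
Let $W$ be the irreducible $M$-module whose highest weight $\delta$ is the sum of the positive roots of $M$. Consider a pair $(\cE, s)$, and suppose that $\cE_M$ has canonical reduction to $Q$ and HN vector $\nu'$. The largest slope of $\cE(W)$ is $m = \pair{\delta}{\nu'}$. This equals $-\deg \sigma^*T_{P/Q}$ and so lies in $\N$. The first step of the HN filtration of $\cE(W)$ comes from a subspace $W^+ \subseteq W$, say of dimension $k$. The stabilizer of $W^+$ in $P$ is exactly $Q$, since $\delta$ is regular for $M$.

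In the given similarity class, choose $(\cE, s)$ with $(m, k)$ lexicographically minimal. Then
\[ \cV := \cE(W) \otimes \cO(-m) \simeq \cO^k \oplus \cN, \]
where $\cN$ has negative slopes. Let $\fh \subseteq \cE(\operatorname{Lie} P)$ be the subbundle with generic fiber $\operatorname{Lie} H_s$. As $H_s$ is connected and we are in characteristic $0$, it is enough to show that $\fh$ preserves $\cO^k$.

Take $\xi \in \fh(U_{12})$. For small $c \in E$, the series $\exp(c\xi)$ converges to an automorphism of $\cE$ over $U_{12}$. Gluing $\cE|_{U_1}$ and $\cE|_{U_2}$ along it gives a $P$-bundle $\cE_c$ on $X$, by Proposition \ref{curve facts}\ref{gaga} and the Tannakian description of torsors.

To carry $s$ along, realize $Y$ as the orbit of a line in a $P$-module $V_0$. Then $s$ corresponds to a line subbundle $\cL \subseteq \cE(V_0)$. It is preserved by $\xi$, and so reglues to a line subbundle $\cL_c \subseteq \cE_c(V_0)$. Over every $R_x$ we have $(\cE_c, \cL_c) \simeq (\cE, \cL)$. Hence $\cL_c$ defines a $Y$-pair $(\cE_c, s_c)$ with the same expansions as $(\cE, s)$.

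The line bundles attached to $s_c$ are obtained by regluing the $\cL_\gamma$. Fix $\gamma$ in a basis of $\Xi$, and let $a \in \cO(U_{12})$ be the scalar by which $\xi$ acts on $\cL_\gamma$. Since $H^1(\cO) = 0$, we can write $a = a_1 - a_2$ with $a_i \in \cO(U_i)$. Thus $\exp(ca)$ is a coboundary for small $c$, and the degree is unchanged. We conclude that $(\cE_c, s_c)$ is similar to $(\cE, s)$.

By Lemma \ref{perturbation}, the bundle $\cV_c = \cE_c(W) \otimes \cO(-m)$ satisfies $\dim H^0(\cV_c) \leq k$. In particular it has no positive slope, and the minimality of $(m,k)$ forces $\dim H^0(\cV_c) = k$. The same lemma now shows that $\xi v$ is a coboundary for every $v \in H^0(\cV)$. Since $\xi$ was arbitrary, the map $\fh \to \cV \to \cN$ given by acting on $v$ vanishes on $H^1$. By Lemma \ref{faithful} this map is zero. Therefore $\fh$ preserves $\cO^k$.
\end{proof}

\subsection{A classification of nonempty Newton strata}\label{classify}$ $

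\begin{theorem}\label{local global}
Assume that $H$ is connected. Let $\nu \in X_*(T)_\Q$ be central in $M$ and integral on $X^*(P)$. Let $S$ be a finite set of closed points, and take $z_x \in Y(K_x)$ for each $x \in S$. The following conditions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item There is a $Y$-pair $(\cE, s)$ of slope $\nu$ with $\cE_M$ semistable, such that $s_x \in P(R_x) z_x$ for $x \in S$ and $s_x \in Y(R_x)$ for $x \notin S$.
\item We have $\displaystyle \sum_{x \in S} \lambda(z_x) - \up{\nu}_Y \in \sum_D \N \rho_D$, where $D$ runs over the colors of $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (ii) says that there are rational numbers $n_D$ with
\begin{equation}\label{numbers}
\sum_{x \in S} \lambda(z_x) = \nu|_{\Lambda_O} + \sum_D n_D \rho_D, \qquad n_D \geq 0, \qquad n_D + \pair{\chi_D}{\nu} \in \Z.
\end{equation}
Assume (i). The line bundle $\cL_D$ is a quotient of $\cE(V_D)$, which is semistable of slope $\pair{\chi_D}{\nu}$. Hence the numbers $n_D$ of Lemma \ref{degree formula} satisfy \eqref{numbers}.

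Conversely, suppose that \eqref{numbers} holds, and define $d \colon \Xi \to \Z$ by
\[ d(\gamma) = \pair{\chi_\gamma}{\nu} + \sum_D r_D n_D. \]
We first construct a pair of degree $d$ with the required expansions. As $H$ is connected, $H^1(K_x, H)$ is trivial by Steinberg's theorem \cite[Theorem 1.9]{Ste}. We may thus write $z_x = g_x y$ with $g_x \in P(K_x)$. Start from the trivial bundle with the constant section $y$, and reglue it by $g_x$ at each $x \in S$ using \cite{BL}. The resulting pair $(\cE, s)$ has the required expansions.

By Lemma \ref{degree formula} and \eqref{numbers}, the homomorphism $d - d_s$ vanishes on $\Lambda_O$. By Lemma \ref{picard} it factors through $X^*(H_{\overline{E}})$. Since $H$ is connected, it is the pairing with a cocharacter $\beta$ of $H_{\overline{E}}$. Pick $x \notin S$, a uniformizer $t$ of $R_x$, and an embedding $\overline{E} \subseteq R_x$. Regluing at $x$ by $\beta(t)^{\pm 1}$ keeps the expansion $s_x = y$. For the appropriate sign, it adds $d - d_s$ to the degree. So we may assume $d_s = d$; in particular $\cE$ has slope $\nu$.

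By Proposition \ref{key}, we may further assume that $H_s$ fixes the canonical reduction $\sigma$, a section of $\cE(P/Q)$. It remains to show that $Q = P$. Suppose not, and let $L$ be the anticanonical bundle of $P/Q$. Then $\deg \sigma^*L < 0$. The $M$-module $V = H^0(P/Q, L)$ is irreducible, it generates $L$, and the center of $M$ acts on it trivially.

Trivialize $\cE$ over $\overline{F}$. Since $H_s$ fixes $\sigma$, there is a $P$-equivariant map
\[ \pi \colon Y_{\overline{F}} \longrightarrow (P/Q)_{\overline{F}} \qquad \text{with } \pi(s) = \sigma. \]
The pullback of a highest weight vector of $V$ has an effective $B$-stable divisor $\sum r_D D$. We get an equivariant isomorphism $\pi^*L \simeq L_\gamma$ with $\gamma = (\eta, (r_D))$ effective, which identifies $V$ with $V_\gamma$. This identification is defined over $E$ up to a scalar, by Schur's lemma.

By Lemma \ref{loops}\ref{cartan}, the map $\cE(V_\gamma) \to \cL_\gamma$ is surjective. Thus $\sigma^*L$ and $\cL_\gamma$ are line bundle quotients of $\cE(V)$ with the same generic kernel, and they coincide. As $\nu$ is central in $M$, we have $\pair{\chi_\gamma}{\nu} = 0$. Hence
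\[ \deg \sigma^*L = d(\gamma) = \sum_D r_D n_D \geq 0, \]
which is a contradiction.
\end{proof}

Let $\cE_{b,P}$ be the canonical reduction of $\cE_b$ to $P = P_b$. A rational section of $\cE_b(Z) = \cE_{b,P}(Z)$ is a rational section of $\cE_{b,P}(Y)$ for a unique $P$-orbit $Y$, and we then say that it lies \emph{generically in $Y$}. Theorem \ref{main intro} follows from the next statement by letting $Y$ vary.

\begin{theorem}\label{main}
Let $b \in B(G)$, and let $Y \subseteq Z$ be a $P_b$-orbit whose open $B$-orbit $O$ has connected stabilizers. Then $\cE_b$ has a section of type $\Omega$ lying generically in $Y$ if and only if
\[ \up{\nu_b}_Y \in \Sigma(O, \Omega) := \theta\big(\Omega \cap O(\BdR)\big) - \Gamma_O. \]
\end{theorem}

\begin{proof}
Let $s$ be such a section. By Lemma \ref{loops}\ref{generic translate}, we can choose the expansions $s_x$ in $O(K_x)$ with $\theta(s_x) = \lambda(s_x)$. Theorem \ref{local global} gives
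\[ \theta(s_\infty) - \up{\nu_b}_Y \in \sum_{x \neq \infty} \big({-\theta(s_x)}\big) + \sum_D \N \rho_D. \]
We have $s_\infty \in \Omega$, and the right side is contained in $\Gamma_O$ by Lemma \ref{monoid}.

Conversely, let $z_\infty \in \Omega \cap O(\BdR)$ satisfy $\theta(z_\infty) - \up{\nu_b}_Y \in \Gamma_O$. By Lemma \ref{monoid}, there are a finite set $S \ni \infty$ and points $z_x \in O(K_x) \cap Z(R_x)$ for $x \in S - \infty$ with $\sum_{x \in S} \theta(z_x) = \up{\nu_b}_Y$. By Lemma \ref{loops}\ref{theta lambda}, condition (ii) of Theorem \ref{local global} holds for $\nu_b$. Let $(\cE, s)$ be the pair provided by that theorem. Then $\cE$ is the canonical reduction of the induced $G$-bundle, which is therefore $\cE_b$. The expansions of $s$ lie in $\Omega$ at $\infty$ and in $Z(R_x)$ elsewhere, so $s$ is a section of type $\Omega$.
\end{proof}

\begin{remark}
The criterion reduces to integer linear programming whenever $\Omega$ is defined by prescribing orders of contact with finitely many $G$-stable closed subschemes of an equivariant completion of $Z$. Indeed, take a smooth completion of $O$ with simple normal crossings boundary, mapping to that of $Z$, on which the subschemes not containing $O$ pull back to divisors. A point $z \in O(\BdR)$ has orders of contact $m_D$ with the boundary components. The vectors $(m_D)$ that occur are exactly those supported on components with a common point. We have $\theta(z) = -\sum m_D \rho_D$, and membership in $\Omega$ is a linear condition on $(m_D)$.
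\end{remark}

\subsection{Unobstructed sections}\label{free}$ $

Here $Z$ is homogeneous, and its open $B$-orbit $O$ has connected stabilizers. The colors, their weights and the map $\lambda$ are those of \S\ref{colors} for $P = G$ and $Y = Z$.

\begin{defn}\label{unobstructed}
Let $s$ be a rational section of $\cE(Z)$. Let $\fh \subseteq \cE(\fg)$ be the subbundle with generic fiber $\operatorname{Lie} H_s$, and put $\cT_s = \cE(\fg)/\fh$. We call $s$ \emph{unobstructed} if $H^1(\cT_s) = 0$, that is, if $H^1(\fh) \to H^1(\cE(\fg))$ is surjective.
\end{defn}

The target of this map classifies first order deformations of $\cE$. The source classifies those of $(\cE, s)$ which are trivial over every $R_x$.

\begin{theorem}\label{mazur}
Let $z \in Z(\BdR)$ and $\Omega = G(\BdR^+) z$. For $b \in B(G)$, the following conditions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\cE_b$ has an unobstructed section of type $\Omega$.
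\item We have $\lambda(z) - \nu_b|_{\Lambda_O} = \sum_D n_D \rho_D$ for some $n_D \geq 0$ with $n_D + \pair{\chi_D}{\nu_b} \in \Z$, where $D$ runs over the colors of $Z$.
\item $\cE_b$ has a section of type $\Omega$ lying generically in the open $P_b$-orbit.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $s$ be as in (i). By Lemma \ref{degree formula}, condition (ii) follows once we show that $\deg \cL_D \geq \pair{\chi_D}{\nu_b}$ for every color $D$. Let $e \colon \cE_b(V_D) \to \cL_D$ be the quotient map. Let $\cV^+$ be the first step of the HN filtration of $\cE_b(V_D)$, which has slope $\pair{\chi_D}{\nu_b}$. Since $V_D$ is absolutely irreducible, there is a least $j \geq 0$ for which the map
\[ \cE_b(\fg)^{\otimes j} \otimes \cV^+ \longrightarrow \cL_D, \qquad \xi_1 \otimes \cdots \otimes \xi_j \otimes v \longmapsto e(\xi_1 \cdots \xi_j v) \]
is nonzero. By minimality it is symmetric in the $\xi_i$. It vanishes when $\xi_1$ lies in $\fh$, again by minimality, because $\fh$ preserves $\ker(e)$. Hence it factors through $\cT_s^{\otimes j} \otimes \cV^+$. The slopes of $\cT_s$ are nonnegative, so those of this bundle are at least $\pair{\chi_D}{\nu_b}$. The inequality follows.

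Assume (ii), and let $Y$ be the open $P_b$-orbit. Its colors are the colors of $Z$ that meet it. The remaining colors are $P_b$-stable, so their weights lie in $X^*(P_b)$ and pair integrally with $\nu_b$. Thus (ii) gives $\lambda(z) - \up{\nu_b}_Y \in \Gamma_O$. By Lemma \ref{loops}\ref{generic translate}, we have $\lambda(z) = \theta(z')$ for some $z' \in \Omega \cap O(\BdR)$. Theorem \ref{main} now yields (iii).

Finally, for $s$ as in (iii), the map $\cE_{b,P}(\operatorname{Lie} P_b) \to \cT_s$ is generically surjective. Its source has nonnegative slopes, so $H^1(\cT_s) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mazur intro}]
Let $V \subseteq E[Z]$ be irreducible of highest weight $\chi$. Then $\gamma(\chi)$ is effective, and Lemma \ref{loops}\ref{cartan} gives $\pair{\chi}{\lambda(z)} = \max_{f \in V} (-\ord f(z))$. Hence condition (ii) above implies the stated inequalities.

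Conversely, assume the inequalities. They are equalities for the weights of invertible functions on $Z$. Since $\Pic(Z) = 0$, each color $D$ is the divisor of a regular eigenfunction, whose weight we may take as $\chi_D$. These weights and those of the invertible functions generate $\Lambda_O$. Therefore (ii) holds with $n_D = \pair{\chi_D}{\lambda(z) - \nu_b}$.
\end{proof}

\begin{example}\label{mazur examples}
Theorem \ref{mazur intro} applies to the following varieties.
\begin{enumerate}[label=(\arabic*)]
\item\label{group} Let $G \times G$ act on $G$ by $(g_1, g_2)z = g_1 z g_2^{-1}$, and take $z = \mu(t)$ for a dominant cocharacter $\mu$ and a uniformizer $t$. A section is a modification $\cE_{b'} \dashrightarrow \cE_b$ of type $\mu$, normalized as in \cite[Proposition 3.1.8]{Hong}. The matrix coefficients of the representation of highest weight $\omega$ form a module of highest weight $(\omega^*, \omega)$, with largest pole order $\pair{\omega^*}{\mu}$. So an unobstructed modification exists if and only if $\nu_b + \nu_{b'}^* \leq \mu$.
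\item Let $\GL_{2n}$ act on nondegenerate alternating forms, and let $z$ be the sum of $n$ standard planes scaled by $t^{\mu_1}, \dots, t^{\mu_n}$, with $\mu$ dominant. The regular eigenfunctions are monomials in the leading Pfaffians, the last of which is invertible. Hence a bundle with slopes $\nu_1 \geq \cdots \geq \nu_{2n}$ has an unobstructed alternating form of this type if and only if
\[ (\nu_1 + \nu_2,\ \nu_3 + \nu_4,\ \dots,\ \nu_{2n-1} + \nu_{2n}) \leq \mu^*. \]
\item Let $Z = \GL_2^3/\GL_2$, the variety of the trilinear period. A section identifies three bundles of rank $2$ over $X - \infty$. The three colors are pulled back from the three projections to $\GL_2^2/\GL_2$. Thus an unobstructed section of a given type exists if and only if each of the three pairs satisfies the inequality in \ref{group}.
\end{enumerate}
\end{example}

\subsection{Explicit forms of the classification}\label{explicit}$ $

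The sets $\Sigma(O, \Omega)$ can often be computed one simple reflection at a time. We use the following case of the rank one analysis of Knop \cite{Knop}.

\begin{defn}
A simple root $\alpha$ \emph{raises} a $B$-orbit $O^-$ to a $B$-orbit $O^+$ if $P_\alpha O^- = O^- \sqcup O^+$ and the map $P_\alpha \times^B O^- \to P_\alpha O^-$ is an isomorphism.
\end{defn}

\begin{lemma}\label{raising}
Suppose that $\alpha$ raises $O^-$ to $O^+$.
\begin{enumerate}[label=(\arabic*)]
\item If $O^+$ is open in a $P$-orbit $Y$ with $P \supseteq P_\alpha$, the closure $D$ of $O^-$ in $Y$ is a color with $\rho_D = \alpha^\vee|_{\Lambda_{O^+}}$ and $\pair{\chi_D}{\alpha^\vee} = 1$. The weights of the other colors are orthogonal to $\alpha^\vee$.
\item We have $\Lambda_{O^+} = s_\alpha \Lambda_{O^-}$ and $\Sigma(O^+, \Omega) = s_\alpha \Sigma(O^-, \Omega) - \N \alpha^\vee$.
\end{enumerate}
\end{lemma}

\begin{proof}
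There is a $P_\alpha$-equivariant map $P_\alpha O^- \to \mathbb{P}^1$ with fiber $O^-$, so $\pair{\chi_D}{\alpha^\vee} = 1$. The other colors do not meet $P_\alpha O^-$ and are thus $P_\alpha$-stable. Pairing the identity $\chi_{\gamma(\chi)} = \chi$ with $\alpha^\vee$ gives $\rho_D = \alpha^\vee$. This proves (1).

The action map identifies $O^+$ with $U_\alpha \times s_\alpha O^-$, where $U_\alpha$ is the root group. Comparing invertible functions, we get $\Lambda_{O^+} = s_\alpha \Lambda_{O^-}$ and $\theta(s_\alpha z) = s_\alpha \theta(z)$ for $z \in O^-(K)$. As $P_\alpha(R)$ is transitive on $\mathbb{P}^1(K)$, every $z' \in O^+(K)$ is a $P_\alpha(R)$-translate of such a point $s_\alpha z$, and $n_D(s_\alpha z) = 0$. Lemma \ref{loops} for $P_\alpha$ gives
\[ \theta(z') = s_\alpha \theta(z) - n_D(z') \alpha^\vee. \]
Apply this to points of $\Omega$ and of $Z(\BdR^+)$. Since $\alpha^\vee \in \Gamma_{O^+}$, we obtain (2).
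\end{proof}

Every color of $Y$ meets $P_\alpha O$ for some simple root $\alpha$ of $M$, since it is not $P$-stable. In the two families below, each $P_\alpha$-orbit consists of two $B$-orbits, one raised to the other. The lemma then determines both $\Sigma(O, \Omega)$ and $\up{\nu_b}_Y$.

\begin{example}
In Example \ref{mazur examples}\ref{group}, the Borel orbits are the cells $BwB$, whose stabilizers are connected. We identify their weight lattices with $X^*(T)$ by $(-w\omega, \omega) \mapsto \omega$. On the closed cell, the pole vectors of $\Omega$ are the $-\kappa$, where $\kappa$ is a weight of the representation of the dual group with highest weight $\mu$ \cite[Theorem 3.2]{MV}. Put $\omega_\beta = 0$ for nonsimple roots $\beta$. Then $\Gr_{G,\mu,b}^{b'}$ is nonempty if and only if one can solve
\[ w^{-1}\nu_b - \nu_{b'} - \kappa = \sum_{\beta > 0,\ w\beta < 0} n_\beta \beta^\vee, \qquad n_\beta \geq 0, \qquad n_\beta + \pair{\omega_{-w\beta}}{\nu_b} + \pair{\omega_\beta}{\nu_{b'}} \in \Z, \]
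with $\kappa$ such a weight and $BwB$ open in $P_b w P_{b'}$.
\end{example}

We next treat exact sequences of arbitrary length. Fix vector bundles $\cE_0, \dots, \cE_m$ on $X$. A \emph{position} of level $k$ is a pair $u = (k,i)$ with $1 \leq i \leq \rk \cE_k$. Let $\nu(u)$ be the $i$-th largest slope of $\cE_k$, counted with multiplicity, and let $h(u)$ be the sum of the $i$ largest slopes.

\begin{defn}
A \emph{matching} is a partition of the positions into \emph{bars}, each consisting of a \emph{tail} of some level $k$ and a \emph{head} of level $k+1$. Let $(e_a)$ be a basis indexed by the bars. For a position $u$ on the bar $a$, put $[u] = e_a$ if $u$ is the tail and $[u] = -e_a$ if $u$ is the head.

Two positions $u = (k,i)$ and $u' = (k,j)$ with $i < j$ form an \emph{inversion}, with vector $[u] - [u']$, in either of the following cases:
\begin{itemize}
\item $u$ is a tail and $u'$ is a head;
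\item both are tails or both are heads, and the other ends of their bars come in the opposite order.
\end{itemize}
Let $I$ be the set of vectors of inversions. For $v \in I$, let $h_v$ be the sum of $h(u)$ over the inversions with vector $v$ and $j = i+1$.
\end{defn}

\begin{cor}
An exact sequence $0 \to \cE_0 \to \cE_1 \to \cdots \to \cE_m \to 0$ exists if and only if some matching has the following properties:
\begin{enumerate}[label=(\roman*)]
\item Any two consecutive positions of the same level and the same slope form an inversion.
\item There are numbers $n_v \geq 0$ with $n_v + h_v \in \Z$ such that
\[ \sum_a \big( \nu(\mathrm{head}(a)) - \nu(\mathrm{tail}(a)) \big) e_a = \sum_{v \in I} n_v v. \]
\end{enumerate}
\end{cor}

\begin{proof}
Let $G = \prod_k \GL_{\rk \cE_k}$ act on the variety $Z$ of exact complexes. By Barannikov's normal form \cite{Bar}, the $B$-orbits correspond to matchings. A representative is the differential that sends each tail to its head. The stabilizers are unit groups of algebras and hence connected. The weight lattice has a basis indexed by the bars, and the coroot of a pair $(u, u')$ restricts to $[u] - [u']$. So the left side of (ii) is the restriction of $-\nu_b$.

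Let $\alpha$ be the simple root of two consecutive positions that do not form an inversion. Then the representative is fixed by a one-parameter unipotent subgroup of $B$ with nontrivial $\alpha$-component, while exchanging the two positions changes the orbit. Hence its stabilizer in $P_\alpha$ has image in $\PGL_2$ lying between the upper unipotent and the upper triangular subgroup. This means that $\alpha$ raises the matching to the exchanged one. The set $I$ gains exactly the vector $\alpha^\vee$ in the process.

Every matching is reached in this way from the unique matching without inversions. The orbit of the latter is therefore closed and has $\Gamma_O = 0$. Lemma \ref{raising} now shows that $\Gamma_O = \sum_{v \in I} \N v$ for every matching.

Condition (i) says that $O$ is open in its $P_b$-orbit. Two consecutive inversions lead to the same smaller orbit exactly when they have the same vector $v$. As $h(u)$ is an integer at a breakpoint, Lemma \ref{raising} gives $\pair{\chi_D}{\nu_b} \equiv h_v \pmod{\Z}$ for the color $D$ with $\rho_D = v$, and $h_v$ is an integer if there is no such color. Thus (ii) says that $-\up{\nu_b}_Y \in \Gamma_O$, and Theorem \ref{main intro} applies.
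\end{proof}

\begin{example}
For $0 \to \cO(-1/2) \to \cO^3 \to \cO(1) \to 0$, condition (i) forces the bars
\[ a = \{(0,1), (1,3)\}, \qquad a' = \{(0,2), (1,2)\}, \qquad a'' = \{(1,1), (2,1)\}. \]
The only nonintegral $h_v$ is $-\frac12$, for $v = e_a - e_{a'}$. Condition (ii) holds because
\[ \tfrac12 e_a + \tfrac12 e_{a'} + e_{a''} = \tfrac12 (e_a - e_{a'}) + (e_{a''} + e_{a'}). \]
\end{example}

\subsection{Curves of positive genus}\label{genus}$ $

Let $X'$ be as in Theorem \ref{transfer intro}. The definitions in \S\ref{deform} and Lemma \ref{degree formula} apply to $X'$ without change. Since the characteristic is $0$, so does Proposition \ref{canonical}, apart from its last sentence \cite{AB, RR}.

\begin{prop}\label{key genus}
Proposition \ref{key} holds on $X'$.
\end{prop}

\begin{proof}
Given a $Y$-pair $(\cE, s)$, let $\cH$ be the schematic closure of $H_s$ in the automorphism group scheme of $\cE$. It is flat and affine over $X'$, hence smooth. Twisting by an $\cH$-torsor gives a pair with the same expansions. The stack of $\cH$-torsors is smooth and algebraic \cite[Proposition 1]{Hei}. Take a smooth irreducible chart $S$ whose image contains the trivial torsor. Degrees are constant on $S$, so $S$ parametrizes pairs similar to $(\cE, s)$.

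After shrinking $S$, we may assume that the canonical reductions form a section $\sigma$ of a $P/Q$-bundle over $X' \times S$. The group $P$ has finitely many orbits on $Y \times P/Q$. So we may also assume that $(s, \sigma)$ takes values in a single orbit on an open subset of $X' \times S$ meeting every fiber over $S$.

Now let $(\cE, s)$ denote the pair at a point of $S(C)$, and define $\fh$ as before. Let $\cI$ be the saturation of the image of $\fh$ in $\cN = \sigma^* T_{P/Q}$. Every class in $H^1(\fh)$ comes from a tangent vector of $S$. Trivialize the corresponding first order deformation of the torsor locally on $X'$. In these trivializations $s$ is constant, and the variation of $\sigma$ is a $0$-cochain in $\cN$ whose coboundary represents the image of the class. Since $(s, \sigma)$ stays generically in one orbit, this cochain lies in $\cI$.

Therefore the map $H^1(\fh) \to H^1(\cI)$ is zero. It is also surjective, as $\fh \to \cI$ is generically surjective, so $H^1(\cI) = 0$. A nonzero subbundle of $\cN$ has negative degree, and thus has nonzero $H^1$ by Riemann--Roch in genus at least $1$. Hence $\cI = 0$, and the connected group $H_s$ fixes $\sigma$.
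\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer intro}]
With Proposition \ref{key genus} in place of Proposition \ref{key}, the proof of Theorem \ref{local global} applies to $X'$. So does the proof of Theorem \ref{main}, once $\cE_b$ is read as some $G$-bundle with HN vector $\nu_b$. Both curves thus lead to the same condition, namely $\up{\nu_b}_Y \in \Sigma(O, \Omega)$ for some $P_b$-orbit $Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983).

\bibitem{Bar} S. Barannikov, \emph{The framed Morse complex and its invariants}, Adv. Soviet Math. \textbf{21} (1994).

\bibitem{BL} A. Beauville and Y. Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris \textbf{320} (1995).

\bibitem{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

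\bibitem{BFH} C. Birkbeck, T. Feng, D. Hansen, S. Hong, Q. Li, A. Wang and L. Ye, \emph{Extensions of vector bundles on the Fargues--Fontaine curve}, arXiv:1705.00710.

\bibitem{CFS} M. Chen, L. Fargues and X. Shen, \emph{On the structure of some $p$-adic period domains}, Camb. J. Math. \textbf{9} (2021).

\bibitem{CT} M. Chen and J. Tong, \emph{Weakly admissible locus and Newton strata in $p$-adic Hodge theory}, preprint (2022).

\bibitem{Far} L. Fargues, \emph{$G$-torseurs en th\'eorie de Hodge $p$-adique}, Compos. Math. \textbf{156} (2020).

\bibitem{FF} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{GN} D. Gaitsgory and D. Nadler, \emph{Spherical varieties and Langlands duality}, Mosc. Math. J. \textbf{10} (2010).

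\bibitem{HV} P. Hamacher and E. Viehmann, \emph{Irreducible components of minuscule affine Deligne--Lusztig varieties}, Algebra Number Theory \textbf{12} (2018).

\bibitem{Hei} J. Heinloth, \emph{Uniformization of $\mathcal{G}$-bundles}, Math. Ann. \textbf{347} (2010).

\bibitem{HongSub} S. Hong, \emph{Classification of subbundles on the Fargues--Fontaine curve}, arXiv:1911.04119.

\bibitem{HongExt} S. Hong, \emph{Extensions of vector bundles on the Fargues--Fontaine curve II}, arXiv:2203.12838.

\bibitem{Hong} S. Hong, \emph{On nonemptiness of Newton strata in the $\BdR^+$-Grassmannian for $\GL_n$}, arXiv preprint (2022).

\bibitem{Ked} K. Kedlaya, \emph{Noetherian properties of Fargues--Fontaine curves}, Int. Math. Res. Not. (2016).

\bibitem{KL} K. Kedlaya and R. Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque \textbf{371} (2015).

\bibitem{Knop} F. Knop, \emph{On the set of orbits for a Borel subgroup}, Comment. Math. Helv. \textbf{70} (1995).

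\bibitem{KKV} F. Knop, H. Kraft and T. Vust, \emph{The Picard group of a $G$-variety}, in: Algebraische Transformationsgruppen und Invariantentheorie, Birkh\"auser, 1989.

\bibitem{LV} D. Luna and T. Vust, \emph{Plongements d'espaces homog\`enes}, Comment. Math. Helv. \textbf{58} (1983).

\bibitem{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007).

\bibitem{RR} S. Ramanan and A. Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. \textbf{36} (1984).

\bibitem{Rap} M. Rapoport, \emph{Accessible and weakly accessible period domains}, appendix to P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem{RT} B. Russo and M. Teixidor i Bigas, \emph{On a conjecture of Lange}, J. Algebraic Geom. \textbf{8} (1999).

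\bibitem{SW} Y. Sakellaridis and J. Wang, \emph{Intersection complexes and unramified $L$-factors}, arXiv:2009.03943.

\bibitem{Ste} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES \textbf{25} (1965).

\bibitem{TL} Y. Takaya and M. Lin, \emph{Categorification of local relative Langlands duality}, arXiv:2601.02258.

\bibitem{Vie} E. Viehmann, \emph{On Newton strata in the $\BdR^+$-Grassmannian}, arXiv:2101.07510.

\bibitem{Wu} J. Wu, \emph{On some non-basic moduli spaces of $p$-adic shtukas}, arXiv:2612.31087.

\end{thebibliography}

\end{document}
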